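\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{de}{Definition}
\newtheorem{alg}{Algorithm}
\newtheorem{exa}{Example}

\newcommand{\cf}{\mathcal F}
\newcommand{\co}{\mathcal O}
\newcommand{\cc}{\mathcal C}
\newcommand{\cv}{\mathcal V}
\newcommand{\ck}{\mathcal K_{\mathcal F}}
\newcommand{\gp}{\mathbb P}
\newcommand{\gq}{\mathbb Q}
\newcommand{\gz}{\mathbb Z}
\newcommand{\gk}{\mathbb K}
\newcommand{\ba}{\mathbf A}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\title[Algebraic integrability in arbitrary dimension]{The Poincar\'e problem in arbitrary dimension: leaves of given genus and leaves of constant moduli}
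\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an algorithm that decides whether a foliation by curves on a projective variety of any dimension is algebraically integrable with leaves of prescribed genus, and computes its first integrals when it is. Every genus and every kind of singularity is allowed. With no bound on the genus or the degree, we also decide whether a foliation is algebraically integrable with leaves of constant moduli. In particular, one can decide whether the general solution of an algebraic differential equation of any order without movable branch points is algebraic. All these results come from one algorithm, which only needs a bound on the dimension of the non-constant part of the Jacobian of the generic leaf.
\end{abstract}

\maketitle

\section{Introduction and Results}

Poincar\'e \cite{Po} asked how to recognize that the general solution of a first order differential equation is algebraic. Painlev\'e \cite{Pa} brought the genus of the solutions into the question. Both problems make sense for any order. An algebraic differential equation of order $n-1$ defines a foliation by curves $\cf$ on a variety of dimension $n$. Its general solution is algebraic exactly when $\cf$ is \emph{algebraically integrable}, that is, when it has $n-1$ algebraically independent rational first integrals. Given a bound on the degree of the leaves, this is a matter of linear algebra. However, Lins Neto \cite{LN} showed that the degree of $\cf$ and the analytic type of its singularities do not provide such a bound, even for $n=2$ and leaves of genus one.

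Most of the work on prescribed genus concerns the plane. Galindo and Monserrat \cite{GM} decide algebraic integrability when there is one dicritical divisor. They also decide integrability with given genus $g\neq1$ when there are two such divisors, or when enough invariant curves are known. With P\'erez-Callejo \cite{GMP}, they treat polynomial first integrals of genus $g\ne1$, and rational ones outside an exceptional case. For non-isotrivial fibrations of genus $g\geq2$, bounds on the degree of the leaves are due to Pereira \cite{Pe2}, Pereira and Svaldi \cite{PS} and Vassiliadis \cite{Va}. In higher dimension there are bounds on the degree of invariant varieties under hypotheses on their singularities; see \cite{So,EK} and the survey \cite{Co}.

For equations of arbitrary order, the classical case is the linear one. There, algebraicity of the general solution is decidable by work of Risch \cite{Ris}, Baldassarri and Dwork \cite{BD} and Singer \cite{Si}. The genus need not be prescribed, but the branch points of the solutions are fixed, so the leaves have constant moduli.

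We treat prescribed genus and constant moduli together, in every dimension. When $\cf$ is algebraically integrable, the Jacobian of its generic leaf has a largest abelian subvariety that does not vary with the leaf. We call its codimension the \emph{moving dimension} $\gamma(\cf)$. It is at most the genus of the leaves. It vanishes exactly when $\cf$ is \emph{isotrivial}, meaning that the general leaves are all birational to one curve.

In the following statements, $\cf$ is an arbitrary foliation by curves on a projective variety of dimension $n$, defined over a finitely generated field of characteristic zero.

\begin{teo}\label{T1}
There is an algorithm, with inputs $\cf$ and an integer $\gamma\geq0$, which always stops and returns either $n-1$ algebraically independent rational first integrals of $\cf$ or ``0''. It returns first integrals whenever $\cf$ is algebraically integrable and $\gamma(\cf)\leq\gamma$.
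\end{teo}

\begin{teo}\label{T2}
There is an algorithm which, given $\cf$ and any integer $g\geq0$, decides whether $\cf$ is algebraically integrable with general leaf of geometric genus $g$.
\end{teo}

\begin{teo}\label{T3}
There are algorithms, whose inputs include no bound on the genus or the degree, that decide:
\begin{description}
\item[a)] whether $\cf$ is algebraically integrable and isotrivial;
\item[b)] given a rational function $x$ which is not constant along $\cf$, whether $\cf$ is algebraically integrable and the branch points of $x$ on the general leaf are independent of the leaf.
\end{description}
\end{teo}

\begin{cor}\label{C1}
Let $P(x,y,y',\dots,y^{(r)})=0$ be an irreducible algebraic differential equation of any order. One can decide whether its general solution is an algebraic function of given genus. If the equation has no movable branch points, one can decide whether its general solution is algebraic.
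\end{cor}

We do not decide integrability when the moduli of the leaves vary and no bound on $\gamma(\cf)$ is given. Our algorithms involve exhaustive searches, and we make no claim about their complexity.

By induction on $n$, it suffices to find one first integral. When the moduli vary, we obtain it from Siegel modular forms and Wronskians; the use of positivity of the canonical sheaf here follows \cite{Pe2,PS}. When the moduli are constant, it comes from an Albanese variety, from a linear differential equation or, as in \cite{GM}, from a linear relation between divisor classes. We use no reduction of singularities of vector fields. The local information that we need is supplied by Scanlon's quantifier elimination for valued differential fields \cite{Sc}.

Section \ref{s2} collects notation and the results that we quote. Section \ref{s3} computes a model on which the general leaf avoids the singularities. Section \ref{s4} deals with fixed branch points (Algorithm \ref{A1}). Section \ref{s5} contains the main algorithm (Algorithm \ref{A2}) and the proofs of the theorems. Section \ref{s6} gives examples.

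\section{Preliminaries}\label{s2}

\subsection{Basic definitions}
We work over the algebraic closure $k$ of $\gq(t_1,t_2,\dots)$. It is a computable field, it embeds in $\mathbb C$, and it contains a copy of every finitely generated field of characteristic zero. A point is \emph{very general} if it is generic over a field of definition of the data at hand. Such points exist over $k$.

Let $X$ be a smooth projective variety of dimension $n$ and $K=k(X)$. A \emph{foliation} $\cf$ is a saturated invertible subsheaf $\ck^{-1}\subset T_X$. Its singular set $\Sing\cf$, where a local generator vanishes, has codimension at least two. It induces foliations on all smooth models of $K$ and of its finite extensions.

Let $\delta\neq0$ be a derivation of $K$ tangent to $\cf$. Its field of constants $K_0$ is algebraically closed in $K$, and a \emph{first integral} is an element of $K_0\setminus k$. If $\cf$ has a first integral in a finite extension of $K$, then it has one in $K$, namely a coefficient of the minimal polynomial. Elements of a differential field are linearly dependent over the constants if and only if their Wronskian vanishes; compare \cite{Pe1}.

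For a rational section $s$ of $\ck^m$, we write $s(\delta)\in K$ for its value on $\delta^{\otimes m}$. For $h\in K$, $d_\cf h$ is the rational section of $\ck$ with value $\delta h$. A prime divisor is \emph{invariant} if $d_\cf h/h$ is regular along it, $h$ being a local equation. Whenever a function $x$ with $\delta x\neq0$ has been chosen, we put $\partial=\delta/\delta x$.

\subsection{Algebraically integrable foliations}
Assume that $\cf$ is algebraically integrable. Then $K$ is the function field of a smooth projective geometrically integral curve $\cc$ over $K_0$, the \emph{generic leaf}, and there is a natural morphism $\cc\to X$.

A valuation of $K/k$ is \emph{horizontal} if it is trivial on $K_0$. The non-trivial horizontal valuations correspond to the closed points of $\cc$, and they are divisorial. A prime divisor of $X$ which is not horizontal is \emph{vertical}. Vertical divisors are invariant, as one sees by differentiating a first integral with non-zero order along them.

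The largest abelian subvariety of $\Jac(\cc)_{\overline{K}_0}$ that comes from $k$ is Galois stable. The quotient by it is an abelian variety $\mathbf P$ over $K_0$, and $\gamma(\cf):=\dim\mathbf P$. If $\gamma(\cf)>0$, then $\mathbf P$ is not geometrically isogenous to an abelian variety defined over $k$. If $\gamma(\cf)=0$, Torelli's theorem shows that $\cc_{\overline K_0}$ is defined over $k$, that is, $\cf$ is isotrivial.

\begin{lem}\label{Lreg}
Let $H$ be a prime divisor of $X$ and $\delta$ a generator of $\cf$ at its generic point. Let $K_1/K_0$ be finite, let $O$ be a valuation ring of $KK_1$ over $\co_{X,H}$, and put $R=O\cap K_1$.
\begin{itemize}
\item[(a)] $\delta O\subset O$. If $H$ is vertical, then $\delta h/h\in O$ for all $h\in(KK_1)^\times$.
\item[(b)] If $\mathcal Y$ is a semistable model of $\cc_{K_1}$ over $R$ and $\eta\in H^0(\mathcal Y,\omega_{\mathcal Y/R}^m)$, then $\eta(\delta)\in O$.
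\end{itemize}
\end{lem}

\begin{proof}
If $H$ is horizontal, then $O$ is unramified over $\co_{X,H}$, so $\delta$ extends to $O$. If $H$ is vertical, then $\delta$ is a logarithmic derivation of $\co_{X,H}$, and such derivations extend to tamely ramified extensions. This proves (a), also for unramified extensions of $O$.

The ring $O$ dominates a point of $\mathcal Y$. \'Etale locally at that point, $\omega_{\mathcal Y/R}$ is generated by $dh$ with $h$ regular or, at a node, by some $dh/h$. Nodes occur only if $H$ is vertical, so (b) follows from (a).
\end{proof}

\subsection{Effective tools}
We use freely elimination theory, the computation of coherent cohomology, and constructive resolution and principalization \cite{BM}. An object that is known to exist, and whose defining property is decidable, can be found by enumeration. In particular, \emph{a first integral can be computed as soon as we know that $K_0\ne k$}. We also need three further facts.

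\begin{itemize}
\item[(E1)] The covers of a curve with given degree and given branch locus can be listed. Their number is computed from the fundamental group, and enumeration finds them all.
\item[(E2)] One can decide whether a differential module over a finite extension of $k(x)$ has finite Galois group \cite{Si}. Indeed, the Galois group of its restriction of scalars to $k(x)$ is computable \cite{Hr,Fe}.
\item[(E3)] For an abelian variety $\ba$, one can compute a basis of $\End(\ba)\otimes\gq$. In characteristic zero, the geometric N\'eron--Severi rank $\rho$ is computable for varieties satisfying the Tate conjecture for divisors \cite{PTL}. Abelian varieties over finitely generated fields satisfy it \cite[Ch.~VI]{FW}. So one enumerates endomorphisms until their rank reaches $\rho(\ba\times\ba)-2\rho(\ba)$.
\end{itemize}

\subsection{Valued differential fields}
A \emph{contractive field} is a field $\gk$ with a derivation $D$ and a Krull valuation $v$, trivial on $\gq$, such that $v(Da)\geq v(a)$ for all $a$. Then $D$ induces a derivation on the residue field. We write $a\equiv b$ for $v(a-b)>0$.

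Scanlon proved the following (\cite{Sc}; see also \cite[\S1.1]{Rid}). \emph{The existentially closed contractive fields are the models of a recursively axiomatized theory, which eliminates quantifiers in the language of rings with $D$ and the relation $v(a)\leq v(b)$.} Every contractive field embeds in such a model. Since the axioms are recursive, the elimination is effective.

Let $Y$ be a smooth affine variety, possibly reducible. Let $\partial$ be a regular vector field on $Y$, and let $x,\kappa$ be regular functions with $\partial x=1$. Suppose that all of these are defined over a finitely generated field $k_0\subset k$.

\begin{de}
The set of \emph{exponents} $\Theta(Y,\kappa)$ consists of the $c\in k$ for which there exist a contractive field $\gk$, an embedding of $k_0(c)$ in $\gk$ on whose image $D$ and $v$ are trivial, a point $y\in Y(\gk)$ and $t\in\gk^\times$ such that
\begin{equation}\label{arc}
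Dt=t,\qquad t\equiv0,\qquad D(h(y))=t\,(\partial h)(y)\ \ (h\in k_0[Y]),\qquad t\kappa(y)\equiv c.
\end{equation}
For $p\in k$ transcendental over $k_0$, we define $\Theta_p(Y,\kappa)$ in the same way, embedding $k_0(p,c)$ and adding the condition $x(y)\equiv p$.
\end{de}

\begin{lem}\label{Lqe}
The sets $\Theta(Y,\kappa)$ and $\Theta_p(Y,\kappa)$ are finite or cofinite, and they can be computed.
\end{lem}

\begin{proof}
It suffices to impose \eqref{arc} on generators of $k_0[Y]$. Thus the existence of $(y,t)$ is an existential formula in $c$ and finitely many parameters. In existentially closed fields it is equivalent to a computable quantifier-free formula. On a trivially valued field of constants, the latter is a Boolean combination of polynomial equations. The lemma follows because existential formulas are preserved by extensions, and every contractive field has an existentially closed extension.
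\end{proof}

\section{Dicritical divisors}\label{s3}

The horizontal valuations centered in $\Sing\cf$ play the role of the dicritical divisors of a plane foliation. We now show how to remove them from the singular set.

\begin{de}
The pair $(X,\cf)$ is \emph{prepared} if either $\cf$ is not algebraically integrable, or the image of $\cc\to X$ does not meet $\Sing\cf$.
\end{de}

The only branch tangent to $\cf$ at a regular point is the smooth formal leaf. Hence, if $(X,\cf)$ is prepared and $\cf$ is algebraically integrable,
\begin{equation}\label{can}
\ck|_{\cc}=\omega_{\cc}.
\end{equation}

\begin{lem}\label{Lexp}
Let $h$ be a unit on $Y$. Assume that, in the function field of every component of $Y$, $h$ is algebraic over the subfield generated by $x$ and the constants of $\partial$. Then $\Theta(Y,\partial h/h)$ is a finite subset of $\gq$.
\end{lem}

\begin{proof}
For some $N$, the Wronskian of the functions $x^ih^j$, $0\le i,j\leq N$, vanishes identically on $Y$. Let $c,y,t$ satisfy \eqref{arc}. Evaluation at $y$ carries $\partial$ to $t^{-1}D$, and $x(y)-t$ is a constant. So there is a relation $\sum m_{ij}=0$, whose terms $m_{ij}=a_{ij}t^ih(y)^j$ have non-zero constant coefficients $a_{ij}$ and exponents $i,j\le N$.

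We have $Dm_{ij}/m_{ij}\equiv i+jc$. Divide the relation by a term $m_{i_0j_0}$ of least valuation and take residues. We obtain a vanishing sum of eigenvectors of $D$, with eigenvalues $(i-i_0)+(j-j_0)c$, and one of the summands is $1$. Eigenvectors with distinct eigenvalues are independent, so some other summand has eigenvalue zero. Therefore $c=(i_0-i)/(j-j_0)$ for some $i,j\leq N$ with $j\neq j_0$.
\end{proof}

\begin{pro}\label{Pprep}
There is an algorithm that computes a birational morphism $X'\to X$, with $X'$ smooth and projective, such that the induced foliation on $X'$ is prepared.
\end{pro}

\begin{proof}
Cover $X$ by finitely many affine open sets $U$ on which $\cf$ has a generator $\delta$ and $\Omega^1$ has a basis $dz_1,\dots,dz_n$. We may assume that $x=z_1$ satisfies $\delta x\ne0$. Let $U^\circ\subset U$ be the set where $\delta x$ does not vanish. Let $\Delta$ be the divergence of $\partial$ with respect to $dz_1\wedge\dots\wedge dz_n$, and let $w_1,\dots,w_s$ generate $k[U]$. Consider the following varieties, each with a vector field and a unit.
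\begin{itemize}
\item $Y_0=U^\circ\times\mathbb G_m$, with coordinate $h_0$ on $\mathbb G_m$ and $\partial h_0=\Delta h_0$.
\item For $1\le j\le s$, the set $Y_j$ of pairs $(y,\tilde y)\in U^\circ\times U^\circ$ with $x(y)=x(\tilde y)$ and $h_j:=w_j(y)-w_j(\tilde y)\neq0$. Here $\partial$ acts on both factors.
\end{itemize}
Compute the sets $\Theta_j=\Theta(Y_j,\partial h_j/h_j)$ for all the charts.

Suppose that $\cf$ is algebraically integrable. Choose a transcendence basis $u_1,\dots,u_{n-1}$ of $K_0$ and write
\[
dz_1\wedge\dots\wedge dz_n=J\,dx\wedge du_1\wedge\dots\wedge du_{n-1}.
\]
Taking the Lie derivative gives $\partial J=\Delta J$, so $h_0/J$ is a constant. All elements of $K$ are algebraic over $K_0(x)$. The projections $Y_j\to U^\circ$ are smooth, hence dominant on every component. By Lemma \ref{Lexp}, all the $\Theta_j$ are finite subsets of $\gq$.

If the computed sets fail this condition, then $\cf$ is not algebraically integrable, and we take $X'=X$. Otherwise, let $e_0$ be a common denominator of their elements and $\theta\in\mathbb N$ a bound on their absolute values. Put $a_0=e_0(\theta+1)$.

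We claim that, if $\cf$ is algebraically integrable, every non-trivial horizontal valuation $v$ has discrepancy $a_X(v)\leq a_0$. Take a chart $U$ meeting its center. Completing $\cc_{\overline K_0}$ at a point over $v$, we get $K\subset\overline K_0((\tau))$ with $v=\ord_\tau$ and $x-x_0=\tau^e$, for some $x_0\in\overline K_0$ and $e\geq1$. The residues of the $u_i$ form a transcendence basis of the residue field of $v$. Hence $dx\wedge du_1\wedge\dots\wedge du_{n-1}$ has order $e-1$ along the divisor defining $v$, and
\[
a_X(v)=v(J)+e-1.
\]

The field $\overline K_0((\tau))$ is contractive for $D=(\tau/e)\,d/d\tau$, and $Dh/h\equiv v(h)/e$ for all $h\ne0$. The inclusion of $K$ gives a point $y$ of $U^\circ$ which satisfies the differential conditions in \eqref{arc} with $t=\tau^e$. Taking $h_0=J$, we find $v(J)/e\in\Theta_0$.

Let $\ell$ be a prime dividing $e$, and let $\sigma$ multiply $\tau$ by a primitive $\ell$-th root of unity. It fixes $x$ and commutes with $D$. Since $v(K^\times)=\gz$, some $w_j$ is not fixed by $\sigma$. The order $i$ of $w_j-\sigma w_j$ is then prime to $\ell$, and the point $(y,\sigma y)$ shows that $i/e\in\Theta_j$. So the full power of $\ell$ in $e$ divides $e_0$. Thus $e\leq e_0$, and the claim follows.

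Now principalize the ideal of $\Sing\cf$ by blow-ups with centers over $\Sing\cf$. Repeat this with the induced foliation, $a_0+1$ times in all, and call the result $X'$. A valuation centered outside the singular set stays outside it. A valuation centered inside it becomes centered in an exceptional divisor, so its discrepancy drops by at least one. Discrepancies over smooth varieties are non-negative. Hence no horizontal valuation is centered in the singular set on $X'$.
\end{proof}

\section{Foliations with fixed critical points}\label{s4}

Throughout this section $n\geq2$ and $x\in K$ satisfies $\delta x\neq0$. We denote by $L$ the algebraic closure of $k(x)$ in $K$.

\begin{de}
The foliation $\cf$ has \emph{fixed critical points} with respect to $x$ if it is algebraically integrable and the branch points of $x:\cc\to\gp^1$ lie in $\gp^1(k)$.
\end{de}

We shall find a first integral of any such foliation by means of two tests. The first one rests on the following result, in which $\cf$ is arbitrary.

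\begin{pro}\label{Pfin}
Let $\kappa\in K$, $h\in K^\times$ and $\nabla=\partial+\kappa$. One can decide whether the $k(x)$-vector space $\cv$ spanned by the elements $\nabla^jh$, $j\geq0$, has finite dimension, and compute a basis if it has.
\end{pro}

\begin{proof}
Replacing $\kappa$ by $\kappa+\partial h/h$, we may assume that $h=1$. Put $\kappa_j=\nabla^j1$. The field $k(x,\kappa_1,\kappa_2,\dots)=k(x,\kappa,\partial\kappa,\dots,\partial^n\kappa)$ is stable under $\partial$, and we replace $K$ by it. Let $U$ be a smooth affine model of $K$ over $k$ on which $x,\kappa,\partial$ are regular. Let $Y$ be a smooth projective model of $K$ over $k(x)$. Choose an effective divisor $Z$ on $Y$ containing the poles of $\partial$ and $\kappa$ with multiplicities so large that $\nabla\co_Y(iZ)\subset\co_Y((i+1)Z)$ for all $i\geq0$. Then
\begin{equation}\label{poles}
\kappa_j\in H^0(Y,\co_Y(jZ)).
\end{equation}
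Compute $\Theta=\Theta_p(U,\kappa)$. Assuming that $\dim\cv=N<\infty$, we prove two claims.

\emph{The set $\Theta$ is finite.} The first linear relation among the $\kappa_j$ has the form $\kappa_N+a_1\kappa_{N-1}+\dots+a_N=0$, and by uniqueness $a_i\in k_0(x)$. Let $c,y,t$ satisfy \eqref{arc} and $x(y)\equiv p$. As $p$ is transcendental over $k_0$, we have $v(a_i(x(y)))\geq0$. The elements $b_j=t^j\kappa_j(y)$ satisfy
\[
b_{j+1}=Db_j+(t\kappa(y)-j)b_j,
\]
so $b_j\equiv c(c-1)\cdots(c-j+1)$ by induction. Multiplying the relation by $t^N$ gives $b_N\equiv0$. Hence $c\in\{0,\dots,N-1\}$.

\emph{Let $H$ be a prime divisor of $Y$, and let $j_H$ be the first index $j$ at which $\ord_H\kappa_j$ is minimal. Then $j_H\in\Theta$.} The minimum exists because $\cv$ has finite dimension and $\ord_H$ is trivial on $k(x)$. Let $\mathcal B\subset K[[t]]$ be the ring of series whose coefficients have $\ord_H$ bounded below. Define
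\[
v\Big(\sum a_jt^j\Big)=(\mu,i)\in\gz\times\gz,
\]
where $\mu=\min_j\ord_Ha_j$ and $i$ is the first index attaining the minimum. With the lexicographic order this is a valuation: it is $\ord_H$ composed with the $t$-adic valuation of the reduction. With $D=t\,d/dt$, the fraction field $\gk$ of $\mathcal B$ is contractive.

Consider the Taylor homomorphism $T:K\to K[[t]]$, $T(f)=\sum_j(\partial^jf)t^j/j!$. Let $S$ be the solution of $S'=T(\kappa)S$ with $S(0)=1$. Then $S^{(j)}=T(\kappa_j)S$ for all $j$, so $S=\sum\kappa_jt^j/j!\in\mathcal B$. It follows that $T(\kappa_j)=S^{(j)}/S\in\gk$. Also $T(x)=x+t$. Therefore $T$ takes values in $\gk$ and defines a point $y\in U(\gk)$. By the definition of $j_H$,
\[
t\,\kappa(y)=DS/S\equiv j_H.
\]
Embed $k_0(p)$ in $\gk$ by sending $p$ to the constant series $x$. Both $D$ and $v$ are trivial on the image, and $x(y)\equiv p$. So $j_H\in\Theta$.

The algorithm is now clear. If $\Theta$ is infinite, then so is $\dim\cv$. Otherwise, let $j_0\geq0$ be an integer not smaller than any integer in $\Theta$. If $\dim\cv<\infty$, the second claim and \eqref{poles} give $\cv\subset H^0(Y,\co_Y(j_0Z))$. Let $N_0$ be the dimension of this space over $k(x)$. Then $\cv$ has finite dimension if and only if $\kappa_0,\dots,\kappa_{N_0}$ are linearly dependent over $k(x)$, and in that case they span $\cv$.
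\end{proof}

\begin{de}
Let $\kappa\in K$, $z\in K\setminus L$ and $\nabla=\partial+\kappa$. Let $\cv$ be the $L$-span of all the $\nabla^j1$ and $\nabla^jz$. The pair $(\kappa,z)$ \emph{passes the linear test} if $\dim\cv<\infty$ and the differential module $\End_L\cv$ has finite Galois group.
\end{de}

This is decidable by Proposition \ref{Pfin} and (E2). Below, algebraic closures are taken inside $\overline K$. The constants $\overline K_0$ and the field $\overline L$ are linearly disjoint over $k$, so $\overline K_0\otimes_k\overline L$ is a subring of $\overline K$.

\begin{lem}\label{Llin}
\begin{itemize}
\item[(a)] If some pair passes the linear test, then $\cf$ has a first integral.
\item[(b)] Suppose that $\kappa=\partial\psi/\psi+\rho$, with $\psi\in\overline K^\times$ and $\rho\in L$, and that $\psi,\psi z\in\overline K_0\otimes\overline L$. Then $(\kappa,z)$ passes the linear test.
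\end{itemize}
\end{lem}

\begin{proof}
(a) Over $\overline L$ the module $\End\cv$ is trivial, so its horizontal sections form a full matrix algebra over $k$. Using matrix units, we find a basis $e_1,\dots,e_N$ of $\cv\otimes_L\overline L$ with $\nabla e_i=\rho e_i$ for a single $\rho\in\overline L$. The non-zero images of the $e_i$ in $\overline K$ have constant ratios. Both $1$ and $z$ are $\overline L$-linear combinations of these images. If $K_0=k$, it follows that $z\in\overline L$, a contradiction.

(b) We have $\psi\nabla f=(\partial+\rho)(\psi f)$. So multiplication by $\psi$ embeds $\cv$ in $(W\otimes_kL',\partial+\rho)$, for some finite-dimensional $k$-space $W\subset\overline K_0$ and some finite extension $L'/L$. This module over $L$ is the tensor product of a module with finite Galois group and a module of rank one. Its endomorphism module therefore has finite Galois group, and $\End\cv$ is a subquotient of it.
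\end{proof}

For the second test, find by enumeration a morphism $a:X\to\ba$ to an abelian variety such that $a^*$ is bijective on regular $1$-forms. Then $\ba$ is isogenous to $\Alb X$. We say that $\cf$ \emph{passes the Albanese test} if there is a non-zero $\varphi\in\End\ba$ such that $\varphi\circ a$ is constant along $\cf$. This is a $\gq$-linear condition on $\varphi$, so it is decidable by (E3). We write $q(\cdot)$ for the irregularity of a smooth projective model of a function field.

\begin{lem}\label{Lalb}
If $\cf$ passes the Albanese test, then it has a first integral. If $\cf$ is algebraically integrable and $q(K_0)>0$, then it passes the test.
\end{lem}

\begin{proof}
Since $a^*$ is injective on $1$-forms, $\varphi\circ a$ is not constant. This gives the first assertion. For the second, let $B$ be a smooth projective model of $K_0$. The map $X\to\Alb B$ is non-constant, and constant along $\cf$. Up to a translation, a multiple of it factors through a non-zero homomorphism $\ba\to\Alb B$. By Poincar\'e reducibility, its composition with a suitable homomorphism $\Alb B\to\ba$ is non-zero.
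\end{proof}

\begin{alg}\label{A1}
\leavevmode\newline
\noindent\emph{Input:} A foliation $\cf$ on $X$, with $n\geq2$, and $x\in K$ with $\delta x\neq0$.

\noindent\emph{Output:} A first integral of $\cf$, or ``0''. As soon as a test is passed, a first integral is found by enumeration and returned.
\begin{itemize}
\item[1.] Replace $X$ by a prepared model on which $x$ is a morphism. Let $\pi:X\to\Gamma$ be its Stein factorization, so that $k(\Gamma)=L$. Let $q$ be the irregularity of a general fiber of $\pi$.
\item[2.] List the connected covers $\Gamma'\to\Gamma$ of degree at most $3^{4q^2}$ which are unramified outside the critical values of $\pi$. For each one, apply the Albanese test to a smooth model of $K\cdot k(\Gamma')$.
\item[3.] Choose $o\in\Gamma$ and put $P=\pi^*o$. For each $\theta$ in a basis of $H^0(X,\ck(P))$ with $\theta(\partial)\notin L$, apply the linear test to $(0,\theta(\partial))$.
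\item[4.] Choose a very ample sheaf $A$ and a basis $s_0,\dots,s_r$ of its sections, with $z=s_1/s_0\notin L$. Let $\mathcal A$ be the set of rational sections $\alpha$ of $\ck$ such that, for every $i$,
\[
\alpha+d_\cf\log(s_i/s_0)\ \text{ is a regular section of $\ck(P)$ on }\{s_i\ne0\}.
\]
If $\mathcal A\ne\emptyset$, choose any $\alpha\in\mathcal A$ and apply the linear test to $(\alpha(\partial),z)$.
\item[5.] Return ``0''.
\end{itemize}
\end{alg}

The set $\mathcal A$ is defined by linear equations in $H^0(X,\ck(P+\dv s_0))$. Two of its elements differ by a section of $\ck(P)$.

\begin{pro}\label{Pfix}
If $\cf$ has fixed critical points with respect to $x$, then Algorithm \ref{A1} returns a first integral.
\end{pro}

\begin{proof}
A cover of $\gp^1$ over $\overline K_0$ whose branch points lie in $\gp^1(k)$ is defined over $k$. So there are a curve $C$ over $k$ and a finite Galois extension $K_1/K_0$, with group $G$, such that $\cc_{K_1}=C_{K_1}$ and $x\in k(C)$. The field $k(C)$ is the algebraic closure of $k(x)$ in $KK_1$, so $G$ acts on it. Replacing $K_1$ by the fixed field of the kernel, we may assume that this action is faithful. Let $B_1$ be an equivariant smooth projective model of $K_1$. Then $X$ is birational to $(B_1\times C)/G$ and $\Gamma=C/G$. The general fiber of $\pi$ is birational to $B_1$, so $q=q(K_1)$.

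\emph{Suppose that $q>0$.} Let $G'$ be the kernel of the action of $G$ on $H^1(B_1,\gz)$, and put $\Gamma'=C/G'$. By Minkowski's lemma, $G/G'$ embeds in $\mathrm{GL}_{2q}(\gz/3)$, so its order is at most $3^{4q^2}$. The group $H^1$ is a birational invariant of smooth projective varieties. Hence, over a dense open subset of $\Gamma$, the cover $\Gamma'$ is the monodromy cover of the local system $R^1\pi_*\gq$. This local system extends to all regular values of $\pi$, so $\Gamma'$ appears in step 2.

The field $K\cdot k(\Gamma')=(KK_1)^{G'}$ has field of constants $K_1^{G'}$. All regular $1$-forms on $B_1$ are $G'$-invariant, so $q(K_1^{G'})=q>0$. By Lemma \ref{Lalb}, the Albanese test is passed.

\emph{Suppose from now on that $q=0$.} By \eqref{can}, a section $\theta$ of $\ck(P)$ restricts to a form on $C_{K_1}$ whose poles are bounded by a divisor defined over $k$. Hence $\theta(\partial)\in K_1\otimes k(C)$. If $\theta(\partial)\notin L$, then $(0,\theta(\partial))$ passes the linear test, by Lemma \ref{Llin}(b) with $\psi=1$. We may therefore assume that $\theta(\partial)\in L$ for all such $\theta$. It then suffices to construct \emph{one} $\alpha\in\mathcal A$ such that $(\alpha(\partial),z)$ satisfies the hypothesis of Lemma \ref{Llin}(b), since any other choice only changes $\rho$.

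The restriction of $A$ to $C_{K_1}$ defines a rational map from $B_1$ to $\mathrm{Pic}(C)$. This map is constant because $q=0$. So on $C_{K_1}$ we have
\[
\dv s_0=Z+\dv\phi,
\]
where $Z$ is a divisor defined over $k$ and $\phi\in(KK_1)^\times$. It follows that $\phi$ and $\phi z$ belong to $K_1\otimes H^0(C,\co_C(Z))$. For $\sigma\in G$, the divisor of $\sigma\phi/\phi$ is $Z-\sigma Z$, so $\sigma\phi/\phi\in K_1^\times\,k(C)^\times$. Put
\[
f=\prod_{\sigma\in G}\sigma\phi\in K,\qquad \psi=f^{1/|G|}.
\]
Then $\psi/\phi\in\overline K_0^{\times}\,\overline L^\times$, and consequently $\psi,\psi z\in\overline K_0\otimes\overline L$.

Let $Z_\Gamma$ be the image of $Z$ on $\Gamma$. Summing the conjugates of the equality for $\dv s_0$, we obtain on $X$
\[
|G|\dv s_0=\pi^*Z_\Gamma+\dv f+V,
\]
where $V$ is a vertical divisor. Choose a form $\beta$ on $\Gamma$ with simple poles and residue divisor $Z_\Gamma-(\deg Z_\Gamma)\,o$, and put
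\[
\alpha=\frac1{|G|}\big(d_\cf\log f+\pi^*\beta|_{\cf}\big).
\]
On $\{s_i\neq0\}$, the function $f\cdot(s_i/s_0)^{|G|}$ has divisor $-\pi^*Z_\Gamma-V$. The components of $V$ are invariant, so they contribute no poles to its logarithmic derivative along $\cf$. The poles coming from $\pi^*Z_\Gamma$ cancel against those of $\pi^*\beta$, up to a section of $\ck(P)$. Thus $\alpha\in\mathcal A$. Finally, $\alpha(\partial)=\partial\psi/\psi+\beta(\partial)/|G|$ and $\beta(\partial)\in L$, as required.
\end{proof}

\section{Rational first integrals with given genus}\label{s5}

We first treat leaves with varying moduli. For $\gamma\geq1$, put
\[
m_\gamma=16\,\gamma(\gamma+1)\,(2^{16\gamma})!.
\]

We need two facts on Siegel modular forms. First, let $\Phi$ be a form of level one and weight $w$, defined over $k$. It assigns a value $\Phi(\mathbf Z,\omega)$ to a principally polarized abelian variety $\mathbf Z$ with a non-zero invariant differential $\omega$ of top degree, and this value is homogeneous of degree $-w$ in $\omega$. Suppose that $\mathbf Z$ has semi-abelian reduction over a discrete valuation ring $R\supset k$, and that $\omega$ generates the top invariant differentials of the model. Then $\Phi(\mathbf Z,\omega)\in R$ \cite[Ch.~V]{FC}.

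Second, in dimension $d$, the $N=4^d$ theta constants embed the moduli space of level $(4,8)$ in projective space \cite[Ch.~V]{Ig}. Their eighth powers have weight $4$ and are permuted by $\mathrm{Sp}_{2d}(\gz)$. Let $e_j$ be the $j$-th elementary symmetric function of these powers. The forms $\Phi_j=e_j^{N!/j}$, $1\leq j\leq N$, then have level one and weight $4\cdot N!$. They have algebraic Fourier coefficients, and they define a morphism with finite fibers from the moduli space $\mathcal A_d$ to $\gp^{N-1}$.

\begin{pro}\label{Pmov}
If $\cf$ is algebraically integrable and $\gamma=\gamma(\cf)\geq1$, then $\cf$ has a first integral which is a quotient of two global sections of $\ck^{m_\gamma}$.
\end{pro}

\begin{proof}
Let $\mathbf P$ be the quotient of $\Jac\cc$ introduced in Section \ref{s2}. By Zarhin's theorem \cite{Za}, $\mathbf Z=(\mathbf P\times\mathbf P^\vee)^4$ has a principal polarization over $K_0$. Fix an isogeny $\mathbf P^8\to\mathbf Z$. Take the forms $\Phi_j$ for $d=8\gamma$, and let $w$ be their weight.

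A basis $\omega_1,\dots,\omega_\gamma$ of the invariant $1$-forms of $\mathbf P$ determines, through the isogeny, a top form $\omega$ on $\mathbf Z$. We also regard the $\omega_i$ as regular forms on $\cc$. Their Wronskian
\[
W(\delta)=\det\big(\delta^{\,l}(\omega_i(\delta))\big)_{0\leq l<\gamma,\ 1\leq i\leq\gamma}
\]
is a non-zero rational section $W$ of $\ck^{\gamma(\gamma+1)/2}$. A change of basis with determinant $\lambda$ multiplies $W$ by $\lambda$ and $\omega$ by $\lambda^8$. Hence
\[
s_j=\Phi_j(\mathbf Z,\omega)\,W^{8w}
\]
is a rational section of $\ck^{m_\gamma}$ that does not depend on the basis, even if the basis is taken over a finite extension of $K_0$.

We check that $s_j$ is regular along every prime divisor $H$. In the notation of Lemma \ref{Lreg}, choose $K_1$ so that $\cc_{K_1}$ has a semistable model $\mathcal Y$ over $R$. Then $\Jac\cc$, $\mathbf P$ and $\mathbf Z$ have semi-abelian models, and homomorphisms extend to them. Choose for $\omega_1,\dots,\omega_\gamma$ a basis of the invariant forms of the model of $\mathbf P$. These forms give sections of $\omega_{\mathcal Y/R}$, so $W(\delta)\in O$ by Lemma \ref{Lreg}. Isogenies are \'etale in residue characteristic zero, so $\omega$ generates the top invariant differentials of the model of $\mathbf Z$. Thus $\Phi_j(\mathbf Z,\omega)\in R$, and $s_j(\delta)\in O$.

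The ratios of the $s_j$ lie in $K_0$. If they all lay in $k$, the moduli point of $\mathbf Z$ would be a $k$-point. Then $\mathbf P$ would be geometrically isogenous to an abelian variety over $k$, which is false.
\end{proof}

For a foliation of degree $r$ on $\gp^n$, this gives a first integral of degree at most $m_\gamma(r-1)$.

The next lemma finds a suitable independent variable for isotrivial leaves of any genus at least two. Its second part is an infinitesimal form of de Franchis' argument.

\begin{lem}\label{Lrig}
Assume that $(X,\cf)$ is prepared and that $\cf$ is algebraically integrable and isotrivial, with leaves of genus at least two. Put $m=420$. There exist $s_0,s_1\in H^0(X,\ck^m)$, with $s_0\neq0$, such that $x=s_1/s_0$ satisfies
\begin{equation}\label{pair}
\delta x\neq0\qquad\text{and}\qquad h:=s_0(\partial)\ \text{ is algebraic over }k(x).
\end{equation}
For every such pair, $\cf$ has fixed critical points with respect to $x$.
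\end{lem}

\begin{proof}
Write $\cc_{K_1}=C_{K_1}$, with $C$ defined over $k$ and $K_1/K_0$ finite Galois. Since $\Aut C$ is finite, the Galois group acts on $k(C)$ through $\Aut C$. Therefore each element of $H^0(C,\omega_C^m)^{\Aut C}$ is a rational section of $\ck^m$ on $X$. It is regular by Lemma \ref{Lreg}(b), applied to $\mathcal Y=C_R$.

These invariant forms are the sections of $\lfloor m(K_{C_0}+\Lambda)\rfloor$, where $C_0=C/\Aut C$ and $\Lambda=\sum(1-1/n_i)p_i$ is the branch divisor. The orbifold $(C_0,\Lambda)$ is hyperbolic. By lowering the orders $n_i$ we reach one of the following cases:
\begin{itemize}
\item genus at least two, with no marked points;
\item genus one, with one point of order $2$;
\item genus zero, with orders $(2,2,2,2,2)$, $(2,2,2,3)$, $(2,3,7)$, $(2,4,5)$ or $(3,3,4)$.
\end{itemize}
All these orders divide $420$, and Riemann--Roch gives two independent sections $s_0,s_1$ in each case. The corresponding $x$ and $h$ lie in $k(C)$, so \eqref{pair} holds.

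Now take any pair satisfying \eqref{pair}. Let $\Gamma_0$ be the smooth projective curve with function field $k(x,h)$. By \eqref{can}, the $m$-forms $h\,(dx)^m$ and $xh\,(dx)^m$ on $\Gamma_0$ pull back to regular forms on $C_{\overline K_0}$. Let $\varepsilon$ be a $k$-derivation of $\overline K_0$, extended to $\overline K_0(C)$ by $\varepsilon(k(C))=0$. It preserves the local rings of $C_{\overline K_0}$.

We claim that $h\,\varepsilon(x)^m$ is regular at every point $b$ of $C_{\overline K_0}$. If the image of $b$ in $\Gamma_0$ is not a $k$-point, then $h$ and $x$ are regular at $b$, and the claim is clear. Otherwise, let $u\in k(\Gamma_0)$ be a uniformizer at that image, and write $h\,(dx)^m=f\,(du)^m$. Then $h\,\varepsilon(x)^m=f\,\varepsilon(u)^m$. Moreover
\[
\ord_b\varepsilon(u)\geq\ord_bu-1=\ord_b(du).
\]
So the order of $h\,\varepsilon(x)^m$ at $b$ is at least that of the regular form $f\,(du)^m$, and the claim is proved.

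The same argument applies to $xh\,\varepsilon(x)^m$. Both functions thus belong to $\overline K_0$, while $x$ does not. Hence $\varepsilon(x)=0$. As this holds for all $\varepsilon$, we conclude that $x\in k(C)$.
\end{proof}

For an invertible sheaf $M$ on $X$, let $c(M)\in H^1(X,\ck)$ be the class of the cocycle $d_\cf\log g_{ij}$, where the $g_{ij}$ are transition functions of $M$. This class is additive in $M$. It vanishes for $M=\co_X(V)$ when $V$ has invariant components.

\begin{alg}\label{A2}
\leavevmode\newline
\noindent\emph{Input:} A foliation $\cf$ on $X$, with $n\geq2$, and an integer $\gamma\geq0$.

\noindent\emph{Output:} A first integral of $\cf$, or ``0''. The algorithm stops as soon as a step produces a first integral or proves that one exists.
\begin{itemize}
\item[1.] Replace $X$ by a prepared model.
\item[2.] For each $m\in\{12,m_1,\dots,m_\gamma\}$, check whether some quotient of two sections of $\ck^m$ is a first integral.
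\item[3.] Choose a very ample sheaf $A$ and sections $s_0,s_1,s_2$ of $A$ such that $x=s_1/s_0$ and $y=s_2/s_0$ are algebraically independent. If $c(\ck)\neq0$ and $2c(A)+d\,c(\ck)=0$ for a positive integer $d$, check whether the Wronskian of the monomials $x^iy^j$, $i+j\leq d$, vanishes.
\item[4.] If $H^0(X,\ck^{12})$ has dimension one, with generator $s$, let $\widetilde X$ be a smooth projective model of $K(s(\delta)^{1/12})$.
\begin{itemize}
\item[4.1.] Apply the Albanese test to $\widetilde X$, using a morphism $a:\widetilde X\to\ba$.
\item[4.2.] If $\dim\ba=1$ and $a$ is not constant along the foliation, run Algorithm \ref{A1} on $\widetilde X$, taking for $x$ a non-constant function on $\ba$.
\end{itemize}
\item[5.] Check whether some pair of sections of $\ck^{420}$ satisfies \eqref{pair}. If so, choose one and run Algorithm \ref{A1} with the corresponding $x$.
\item[6.] Return ``0''.
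\end{itemize}
\end{alg}

The conditions in steps 2 and 5 are systems of polynomial equations and inequations in the coordinates of the sections; the algebraicity in \eqref{pair} means that $dx\wedge dh=0$. In step 3, a vanishing Wronskian gives a relation between $x$ and $y$ over $K_0$, which forces $K_0\neq k$. So Algorithm \ref{A2} stops on every input, and any first integral that it announces exists.

\begin{pro}\label{Pone}
If $\cf$ is algebraically integrable and $\gamma(\cf)\leq\gamma$, then Algorithm \ref{A2} returns a first integral.
\end{pro}

\begin{proof}
If $\gamma(\cf)\geq1$, step 2 succeeds by Proposition \ref{Pmov}. So assume that $\cf$ is isotrivial, and let $g$ be the genus of $\cc$.

\emph{Case $g\geq2$.} Step 5 succeeds by Lemma \ref{Lrig} and Proposition \ref{Pfix}.

\emph{Case $g=0$.} Let $d$ be the degree of $A$ on $\cc$. By \eqref{can}, $A^2\otimes\ck^d$ has degree zero on $\cc$, so it is trivial there. It is therefore the sheaf of a vertical divisor, and $2c(A)+d\,c(\ck)=0$. The restriction of $c(\ck)$ to $H^1(\cc,\omega_\cc)$ is the first Chern class of $\omega_\cc$, which is not zero. So step 3 computes this value of $d$. The image of $\cc$ under $(s_0:s_1:s_2)$ lies on a plane curve of degree at most $d$ over $K_0$, so the Wronskian vanishes.

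\emph{Case $g=1$.} Let $\omega$ be a non-zero regular form on $\cc$, and let $\Delta\in K_0^\times$ be the discriminant of $(\Jac\cc,\omega)$. The section $\Delta\omega^{12}$ of $\ck^{12}$ does not depend on $\omega$. It is regular on $X$ by Lemma \ref{Lreg}(b), because the discriminant is a modular form of weight $12$. By \eqref{can}, $\ck$ is trivial on $\cc$. Hence, if $h^0(X,\ck^{12})\geq2$, the quotient of two independent sections is a first integral, and step 2 succeeds.

Otherwise we may take $s=\Delta\omega^{12}$ in step 4. Then $k(\widetilde X)=KK_1$, where $K_1=K_0(\Delta^{1/12})$. Over $K_1$ we can normalize $\omega$ so that $\Delta=1$. The Weierstrass invariants then satisfy $c_4^3=j$ and $c_6^2=j-1728$ with $j\in k$, so they lie in $k$. Thus $\Jac(\cc)_{K_1}=E_{K_1}$ for an elliptic curve $E$ over $k$. A curve of genus one has a non-constant morphism to its Jacobian over its own ground field. We obtain a morphism $\widetilde X\to E$ which is not constant along the foliation.

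If $q(K_1)>0$, step 4.1 succeeds by Lemma \ref{Lalb}. If $q(K_1)=0$, then $q(KK_1)\leq q(K_1)+g=1$. So $\ba$ is an elliptic curve, and $a$ is not constant along the foliation. The map $\cc_{K_1}\to\ba_{K_1}$ is unramified, so the foliation has fixed critical points with respect to any non-constant function on $\ba$. Step 4.2 succeeds by Proposition \ref{Pfix}.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{T1}]
After resolving the singularities of the variety, we may assume that it is smooth. We describe, by induction on $n$, a procedure that either certifies algebraic integrability or returns ``0''. For $n=1$, every foliation is algebraically integrable.

For $n\geq2$, run Algorithm \ref{A2}, and return ``0'' if it does. Otherwise we have a first integral $u$. Choose a very general $b\in k$, and let $\cf_b$ be the foliation induced on a smooth projective model of a component of $\{u=b\}$. This foliation is obtained from the geometric generic fiber of $u$ by extension of scalars. Therefore $\cf$ is algebraically integrable if and only if $\cf_b$ is. In that case the generic leaf of $\cf_b$ is a base change of that of $\cf$, and the constant part of the Jacobian stays constant. So $\gamma(\cf_b)\leq\gamma(\cf)$.

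Apply the procedure to $\cf_b$, which has ambient dimension $n-1$. By Proposition \ref{Pone} and induction, integrability is certified whenever $\cf$ is algebraically integrable and $\gamma(\cf)\leq\gamma$. Once it is certified, $n-1$ algebraically independent first integrals are found by enumerating $K$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T2} and \ref{T3} and Corollary \ref{C1}]
Run the algorithm of Theorem \ref{T1}, with $\gamma=g$ for Theorem \ref{T2} and $\gamma=0$ for Theorem \ref{T3}. Foliations with fixed critical points are isotrivial, so in all cases the output ``0'' means that the answer is negative.

If first integrals are returned, they give equations for the leaf through a very general point. We compute its genus, and we check whether the branch points of $x$ on it are algebraic over the field of definition of $\cf$ and $x$. The foliation is isotrivial if and only if the leaves through two independent very general points are birational. This is decidable by comparing their $j$-invariants when the genus is one, and their tricanonical models when it is larger.

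For the corollary, apply these results to the foliation defined by $d/dx$ on the hypersurface $P=0$. Without movable branch points, algebraic integrability is equivalent to the property in Theorem \ref{T3}~b).
\end{proof}

\section{Examples}\label{s6}

The following examples show the role of the different steps.

\begin{exa}
The equation $y'''=12yy'$ defines a foliation of degree two on $\gp^3$, with $\ck=\co(1)$. The polynomials
\[
g_2=12y^2-2y'',\qquad g_3=4y^3-g_2\,y-(y')^2
\]
are first integrals, and the leaves are the elliptic curves $(y')^2=4y^3-g_2y-g_3$. Thus $\gamma(\cf)=1$. The $j$-invariant $1728\,g_2^3/(g_2^3-27g_3^2)$ is a quotient of two polynomials of degree six, in agreement with Proposition \ref{Pmov}. On its fibers the foliation is isotrivial.
\end{exa}

\begin{exa}
Let $\psi:C\to E$ be a non-constant map from a curve of genus two to an elliptic curve with invariant form $dz$. For $\lambda\in k$, consider the foliation $dz=\lambda\,\psi^*dz$ on $C\times E$. It has no singular points, and its canonical sheaf does not depend on $\lambda$.

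For $\lambda\in\gz$, the leaves are graphs of maps $C\to E$. They have genus two and unbounded degree. For $\lambda\in\gq$, they are unramified covers of $C$, of unbounded genus. So the degree cannot be bounded by local data and the genus, and Theorem \ref{T3} is not a consequence of Theorem \ref{T2}. The Albanese test is passed exactly when $\lambda\in\End(E)\otimes\gq$.
\end{exa}

\begin{exa}
Let $\beta$ be a form on an elliptic curve $E$ with simple poles at two points $p_1,p_2$ and residues $1,-1$. Consider the foliation $dy/y=\beta$ on $E\times\gp^1$. It is algebraically integrable exactly when $N\beta=df/f$ for some $N\geq1$ and $f\in k(E)$. For the least such $N$, the leaves $y^N=bf$ have genus one and degree $N$ over $E$. The Albanese test is never passed here. Taking for $x$ a non-constant function on $E$, the pair $(0,y)$ passes the linear test exactly in the integrable case.
\end{exa}

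\begin{exa}
Take $\partial=\partial_x+y^2\partial_y$ on the affine plane $U$, and $\kappa=-\lambda y$ with $\lambda\in k^\times$. In the notation of Proposition \ref{Pfin},
\[
\kappa_j=(-1)^j\lambda(\lambda-1)\cdots(\lambda-j+1)\,y^j .
\]
For a solution of \eqref{arc}, the element $\mu=-ty$ satisfies $D\mu=\mu-\mu^2$. So a constant residue of $\mu$ is $0$ or $1$. Both values occur, for $y=0$ and $y=-1/t$, and hence $\Theta_p(U,\kappa)=\{0,\lambda\}$. The space $\cv$ has finite dimension exactly when $\lambda$ is a positive integer, and then $\dim\cv=\lambda+1$. The exponents detect this dimension, which the degrees of $\partial$ and $\kappa$ do not bound.
\end{exa}

\end{document}
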